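\documentclass[a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Soliton resolution for non-abelian CSS]{Soliton resolution for the non-abelian self-dual Chern--Simons--Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the self-dual Chern--Simons--Schr\"odinger equation with a compact simple gauge group $G$ and adjoint matter (the Dunne--Jackiw--Pi--Trugenberger model), whose vortices correspond to harmonic two-spheres in $G$. We prove soliton resolution for smooth solutions of any size, with no symmetry assumption. At a finite blow-up time, a finite energy solution splits, up to gauge, into decoupled vortices and a finite energy radiation. Each singular point carries a charge in $8\pi\mathbb N$, and the collapse is at least as fast as the pseudoconformal one. A global solution with finite variance splits into moving vortices and a free wave. It follows that $8\pi$ is the sharp threshold for global existence, for every $G$.

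The proof uses two connections, built from the solution, whose curvatures are bounded in $L^2$ by the conserved energy. At each time, the map comparing their Uhlenbeck gauges is almost harmonic, and it carries all of the concentration.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the non-abelian version of the Jackiw--Pi model \cite{JP}, introduced by Grossman \cite{Gro} and by Dunne--Jackiw--Pi--Trugenberger \cite{DJPT}. Let $G$ be a compact, simply connected, simple Lie group, realized by unitary matrices, with Lie algebra $\g$. The fields are a $\g$-valued $1$-form $A$ and a $\g_{\mathbb C}$-valued function $\phi$ on $\R^{1+2}$. The action is
\[
\int\tfrac12\langle A\wedge dA\rangle+\tfrac16\langle A\wedge[A\wedge A]\rangle
+\int\Big(\tfrac12\Im\langle\bar\phi,D_t\phi\rangle+\tfrac12|D_x\phi|^2-\tfrac14|[\phi,\bar\phi]|^2\Big)\,dt\,dx .
\]
Here $D_\alpha=\partial_\alpha+[A_\alpha,\cdot\,]$. Conjugation, $\Re$ and $\Im$ refer to the real form $\g$, so that $\bar X=-X^\dagger$. The invariant inner product $\langle\cdot,\cdot\rangle$ is extended bilinearly to $\g_{\mathbb C}$, and $|X|^2=\langle X,\bar X\rangle$. We normalize it so that the long roots have length one. For $SU(N)$ this means $\langle X,Y\rangle=-2\operatorname{tr}XY$.

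The static theory of this model is well understood. Its finite charge vortices are the harmonic maps $S^2\to G$, and they include the solutions of the Liouville and Toda systems \cite{DJPT,Dun}. The evolution is $L^2$-critical and focusing, and it is not known to be integrable. The soliton resolution conjecture predicts that \emph{these vortices account for all blow-up and all failure of dispersion, whatever the size of the solution}.

We prove this for every smooth finite energy solution at a finite blow-up time, and for every regular global solution with finite variance. Earlier work on this question treats the gauge group $U(1)$ under equivariance, where the vortex is unique up to symmetries and at most one appears \cite{KKO2}. Here the vortices form noncompact families with no uniform explicit description, and several of them can collapse at one point on different scales. We avoid linearizing around them. Instead we reduce the problem, at each fixed time, to the bubbling theory of almost harmonic maps.

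\subsection{The equation}

Write $F_{\alpha\beta}=\partial_\alpha A_\beta-\partial_\beta A_\alpha+[A_\alpha,A_\beta]$ and $\mu=\mu(\phi)=i[\phi,\bar\phi]\in\g$. The Euler--Lagrange equations are
\begin{equation}\tag{CSS}\label{CSS}
\left\{\begin{aligned}
&iD_t\phi+D_jD_j\phi+i[\mu,\phi]=0,\\
&F_{t1}=-\Re[\bar\phi,D_2\phi],\qquad F_{t2}=\Re[\bar\phi,D_1\phi],\\
&F_{12}=\tfrac12\mu .
\end{aligned}\right.
\end{equation}
The last line is the \emph{Gauss law}. A pair $(A,\phi)$ on $\R^2$ satisfying it is called a \emph{configuration}.

\subsubsection*{Symmetries and conservation laws}
A $G$-valued function $g$ acts by the gauge transformation
\[
g\cdot A=gAg^{-1}-(dg)g^{-1},\qquad g\cdot\phi=g\phi g^{-1}.
\]
The system is also invariant under translations, rotations, constant phases, the $L^2$-scaling, and the pseudoconformal transformation \cite{DJPT}
\begin{equation}\label{eq:pc}
\phi(t,x)\mapsto t^{-1}e^{i|x|^2/4t}\phi(-1/t,x/t).
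\end{equation}
Under changes of variables, $A$ is pulled back as a $1$-form. With $D_\pm=D_1\pm iD_2$, the \emph{charge} and the \emph{energy} are
\[
M=\int|\phi|^2,\qquad E=\frac12\int|D_+\phi|^2 .
\]
A \emph{finite energy solution} is a smooth solution for which $M$ and $E$ are finite and independent of time.

\subsubsection*{Self-duality and vortices}
The energy vanishes exactly when $D_+\phi=0$. Given a nonconstant harmonic map $\omega:\R^2\to G$ with $\nabla\omega\in L^2$, we call
\begin{equation}\label{eq:vortex}
B=\tfrac12\,\omega^{-1}d\omega,\qquad Q=-\tfrac12\,\omega^{-1}(\partial_1-i\partial_2)\omega
\end{equation}
a \emph{vortex}. The set of vortices is invariant under translations, scalings and constant gauge transformations. Up to gauge, these are all the smooth zero energy configurations with $0<M<\infty$, and their charges lie in $8\pi\mathbb N$ (Section~\ref{sec:vortices}).

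\subsubsection*{The Cauchy problem}
\emph{Regular data} are configurations $(A^0,\phi^0)$ such that $\phi^0\in H^\infty$ and $A^0$ is bounded together with all its derivatives. A \emph{regular solution} is a solution for which $\phi$, $A_t$ and $A_j-A^0_j$ are smooth functions of $t$ with values in $H^\infty$. Regular data have a maximal regular solution on some $[0,T)$, unique up to gauge, and it is a finite energy solution. If $T<\infty$, then $\|D_x\phi(t)\|_{L^2}$ is unbounded. These facts are proved in Appendix~\ref{app}.

\subsection{Known results}

The zero curvature form of the static equations is due to \cite{DJPT}. Dunne \cite{Dun} used it to identify the vortices with the harmonic spheres classified by Uhlenbeck \cite{U2}. The energy of these spheres is quantized, by Valli \cite{Val} and Burstall--Rawnsley \cite{BR}. We know of no earlier result on the large data dynamics of the non-abelian system.

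The abelian equation is contained in \eqref{CSS}. Take a unit vector $X$ in a long root space, and put $H=-\mu(X)$, so that $|H|=1$ and $[H,X]=iX$. The ansatz $\phi=uX$, $A=\mathsf AH$ gives the self-dual Jackiw--Pi equation for $(\mathsf A,u)$. For its Cauchy theory, see \cite{BBS,LST}.

Under equivariance, much more is known about the abelian equation. Liu--Smith \cite{LS} proved scattering below the charge of the vortex, and Li--Liu \cite{LL} classified the threshold solutions. Finite energy blow-up solutions were constructed in \cite{KK} and, in the radial class, in \cite{KKO1}. The result closest to ours is the theorem of Kim--Kwon--Oh \cite{KKO2}. It resolves equivariant solutions into at most one vortex and a radiation, for $H^1$ solutions in finite time and for $H^{1,1}$ solutions in infinite time.

T.~Kim and Kwon \cite{KimKwon} proved soliton resolution without symmetry for a self-dual equation in one dimension, the Calogero--Moser derivative NLS. For the mass-critical NLS, quantization of the concentrated mass was conjectured by Merle--Rapha\"el \cite{MR}, who proved it near the ground state.

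\subsection{Main results}

\begin{thm}[Resolution in finite time]\label{thm:finite}
Let $(A,\phi)$ be a finite energy solution on $[0,T)$, $T<\infty$. There exist a finite set $Z\subset\R^2$, positive integers $(n_p)_{p\in Z}$, and a configuration $(A^*,\phi^*)\in H^1_\loc$ with $\phi^*,D^*_x\phi^*\in L^2$, such that the following hold as $t\to T$.
\begin{enumerate}
\item (Quantization) We have $M=M[\phi^*]+8\pi\sum_pn_p$ and
\[
|\phi(t)|^2dx\rightharpoonup|\phi^*|^2dx+8\pi\sum_{p\in Z}n_p\delta_p .
\]
\item (Resolution) For each $t$ there are $g(t)\in H^2_\loc(\R^2;G)$, finitely many vortices $(B_j(t),Q_j(t))$, and points $p_j(t)\in Z$, with $\sum_{p_j=p}M[Q_j]=8\pi n_p$ for every $p\in Z$, such that
\begin{align*}
g(t)\cdot\phi(t)-\phi^*-\sum_jQ_j(t)&\to0\quad\text{in }L^2,\\
g(t)\cdot A(t)-A^*-\sum_jB_j(t)&\to0\quad\text{in }L^2_\loc,
\end{align*}
and $\sum_{j\ne k}\int|Q_j(t)||Q_k(t)|\to0$. Here $A(t)$ denotes the spatial part.
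\item (Speed of collapse) For every $R>0$,
\begin{equation}\label{eq:speed}
\limsup_{t\to T}\sum_j\int\min\Big\{\frac{|x-p_j|}{T-t},R\Big\}^2|Q_j(t)|^2\,dx\le8E .
\end{equation}
\item (Dichotomy) If $Z=\emptyset$, then $\|D_x\phi(t)\|_{L^2}$ stays bounded. Otherwise $E>0$ and, for $t$ near $T$,
\[
\|D_x\phi(t)\|_{L^2}\gtrsim\frac1{M\sqrt E\,(T-t)} .
\]
\end{enumerate}
\end{thm}

\begin{thm}[Resolution in infinite time]\label{thm:global}
Let $(A,\phi)$ be a regular solution on $[0,\infty)$ with $|x|\phi^0\in L^2$. There exist a finite set $V\subset\R^2$, positive integers $(n_v)_{v\in V}$, a function $\phi^+\in L^2$, and a connection $A^*\in H^1_\loc$ with the following property. For large $t$ there are $g(t)\in H^2_\loc(\R^2;G)$, vortices $(B_j(t),Q_j(t))$, and velocities $v_j(t)\in V$, with $\sum_{v_j=v}M[Q_j]=8\pi n_v$, such that
\[
g(t)\cdot\phi(t)-e^{it\Delta}\phi^+-\sum_je^{i(\frac12v_j\cdot x-\frac14|v_j|^2t)}Q_j(t)\to0\quad\text{in }L^2
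\]
and $\sum_{j\ne k}\int|Q_j||Q_k|\to0$ as $t\to\infty$. Moreover, for every $R>0$,
\begin{gather}
\Big\|g(t)\cdot A(t)-t^{-1}A^*(\cdot/t)-\sum_jB_j(t)\Big\|_{L^2(|x|\le Rt)}\to0,\notag\\
\limsup_{t\to\infty}\sum_j\int\min\{|x-tv_j|,R\}^2|Q_j(t)|^2\,dx\le\|x\phi^0\|_{L^2}^2 .\label{eq:speed2}
\end{gather}
\end{thm}

\begin{cor}[Threshold]\label{cor:threshold}
A maximal regular solution with $M\le8\pi$ is global. If in addition $|x|\phi^0\in L^2$, then $V=\emptyset$ in Theorem~\ref{thm:global}, so the solution scatters up to gauge.
\end{cor}

\subsubsection*{Comments on the results}\

1. \emph{Optimality of the charges.} The radial abelian blow-up solutions of \cite[Theorem 1.1]{KKO1} can be taken with $H^\infty$ data and charge arbitrarily close to $8\pi$. They concentrate exactly $8\pi$, at a scale comparable to $(T-t)|\log(T-t)|^{-2}$. Hence the threshold is sharp for every $G$. Every $n_p\ge2$ also occurs: apply \eqref{eq:pc} to the equivariant Jackiw--Pi vortex of charge $8\pi n_p$.

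2. \emph{Optimality of the speed.} Applying \eqref{eq:pc} to any vortex with $|x|Q\in L^2$ gives a finite energy blow-up solution with $8E=\|xQ\|_{L^2}^2$. Thus the constant in \eqref{eq:speed} is sharp. Conversely, \eqref{eq:speed} shows that a vortex arising as a profile at the scale $T-t$ has finite variance. Self-similar and log-log blow-up are excluded at every charge.

3. \emph{Bubble trees.} These occur, in contrast to \cite{KKO2}. In $SU(4)$, place one solution from Comment~1 with $n_p=1$ and one with $n_p=2$ in the two diagonal $2\times2$ blocks. They can be made to collapse at the same point and time, and their scales differ.

4. \emph{Toda reductions.} The gauge invariant conclusions apply to all invariant reductions of \eqref{CSS}, including the time-dependent Toda and affine Toda systems of \cite{DJPT}. For instance, $\phi=u_1X+u_2\bar X$, $A=\mathsf AH$ describes two abelian fields of opposite charges, whose flux has no sign.

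5. \emph{Scope.} The decomposition holds for all times near the endpoint, in the sense used by Jendrej--Lawrie--Schlag \cite{JLS} for the harmonic map flow. Every sequence of times has a subsequence along which the profiles are fixed (Proposition~\ref{prop:bubbling}). We do not prove that these profiles, or their number, are independent of the sequence. The radiation and the integers $n_p$ are independent of it. Global solutions of infinite variance and other representations of $G$ are not treated.

\subsection{Strategy of the proof}\

1. \emph{Two connections with subcritical curvature.} The conservation laws bound the curvature of $A$ only in $L^1$, which is the critical norm. Regard $\phi$ as the real $1$-form $\Phi=\Re(\phi\,dz)$. For a vortex, the connections $A\pm\Phi$ are flat. For any configuration, their curvatures are $\mp\Im D_+\phi$, so the energy bounds them in $L^2$. Thus $A\pm\Phi$ do not concentrate, even when $A$ and $\Phi$ do.

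2. \emph{An almost harmonic map.} Put each of $A\pm\Phi$ in an Uhlenbeck gauge, and let $u$ be the map comparing the two gauges. Then $\Phi=-\frac12u^{-1}du$ up to compact terms. The other component $\Re D_+\phi$ bounds the tension of $u$ in $L^{3/2}_\loc$. The energy identity for almost harmonic maps now gives an $L^2$ decomposition along \emph{every} sequence of times.

3. \emph{Uniqueness of the radiation.} Self-duality bounds the charge current and the electric field by $|\phi||D_+\phi|$. The first bound makes $|\phi|^2dx$ converge and gives \eqref{eq:speed}. The second, combined with a mollifier built from parallel transport, makes $(A,\phi)$ converge in $L^1_\loc$ in a temporal gauge. This identifies the radiations of different sequences.

4. \emph{Infinite time.} The fields $\phi$, $D_+\phi$ and $z\phi+2itD_+\phi$ solve one linear equation, whose flow preserves the $L^2$ norm. Hence the pseudoconformal transform of a finite variance solution has finite energy. As in \cite{KKO2}, this reduces Theorem~\ref{thm:global} to Theorem~\ref{thm:finite}.

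\subsection{Notation}
We write $z=x^1+ix^2$, $\partial_\pm=\partial_1\pm i\partial_2$, $D=D_x$, $f=D_+\phi$, and $\|\cdot\|_p=\|\cdot\|_{L^p(\R^2)}$. Repeated spatial indices are summed. The disc of radius $r$ about $x$ is $\mathbb D_r(x)$. We use Kato's inequality $|\nabla|v||\le|Dv|$ without comment. The normalization gives $\|\ad Y\|\le|Y|$ for $Y\in\g$. Since $\langle Y,\mu(v)\rangle=i\langle[Y,v],\bar v\rangle$, it follows that
\begin{equation}\label{eq:mu}
|\mu(v)|\le|v|^2 .
\end{equation}

\subsection*{Organization of the paper}
Section~\ref{sec:identities} contains the covariant identities, and Section~\ref{sec:vortices} the facts about vortices. Section~\ref{sec:bubbling} proves the fixed-time decomposition. The main results are proved in Section~\ref{sec:proofs}. Appendix~\ref{app} treats the Cauchy problem.

\section{Covariant identities}\label{sec:identities}

\subsection{The self-dual form}
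Set $\widetilde A_t=A_t+\frac12\mu$ and $\widetilde A_j=A_j$, with covariant derivative $\widetilde D$ and curvature $\widetilde F$. In the abelian case, this modified connection and the equation for $D_+\phi$ below are from \cite{KK,KKO1}. The term $\mathcal K$ vanishes in that case.

\begin{prop}[Conjugation identities]\label{prop:conj}
A smooth solution satisfies
\begin{equation}\label{eq:sd}
\widetilde D_t\phi=iD_-f,\qquad \widetilde F_{t1}+i\widetilde F_{t2}=i[\bar\phi,f].
\end{equation}
For any $\alpha,\beta,\gamma\in\mathbb C$, the field $\psi=(\alpha z+\beta)\phi+(2i\alpha t+\gamma)f$ satisfies
\begin{gather}
\widetilde D_t\psi=iD_-D_+\psi+\mathcal K\psi,\qquad \mathcal K\psi:=[\mu,\psi]+i[[\bar\phi,\psi],\phi],\label{eq:lin}\\
\partial_t|\psi|^2=2\Re\big(i\partial_-\langle D_+\psi,\bar\psi\rangle\big).\label{eq:cont}
\end{gather}
\end{prop}

\begin{proof}
By the Gauss law,
\begin{equation}\label{eq:factor}
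D_-D_+=D_jD_j+\tfrac i2\ad\mu,\qquad D_+D_-=D_-D_+-i\ad\mu .
\end{equation}
This gives the first equation in \eqref{eq:sd}. For the second, use $\widetilde F_{tj}=F_{tj}-\frac12D_j\mu$ together with
\[
F_{t1}+iF_{t2}=\tfrac i2\big([\bar\phi,f]+[\phi,D_+\bar\phi]\big),\qquad D_+\mu=-i[\bar\phi,f]+i[\phi,D_+\bar\phi].
\]

The map $\mathcal K$ is pointwise and complex linear, and $\mathcal K\phi=0$. So $\phi$ solves \eqref{eq:lin}. Applying $D_+$ to the equation for $\phi$ gives
\[
\widetilde D_tf=iD_+D_-f+i[[\bar\phi,f],\phi],
\]
which is \eqref{eq:lin} for $f$, by \eqref{eq:factor}. Since $D_-D_+(z\phi)=zD_-f+2f$, the field $z\phi+2itf$ solves \eqref{eq:lin} as well.

Finally, $\Re\langle\mathcal K\psi,\bar\psi\rangle=\Re\big(i|[\bar\phi,\psi]|^2\big)=0$. Pairing \eqref{eq:lin} with $\bar\psi$ gives \eqref{eq:cont}.
\end{proof}

\subsection{Two consequences of the energy bound}
The next lemma plays the role of Banica's inequality \cite{Ban} for the minimal mass NLS. Here it holds at every charge.

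\begin{lem}[Transport of charge]\label{lem:flux}
For a finite energy solution and a Lipschitz function $\eta\ge0$,
\begin{equation}\label{eq:flux}
\|\eta\phi(t)\|_2\le\|\eta\phi(t')\|_2+\sqrt{8E}\,\|\nabla\eta\|_\infty|t-t'| .
\end{equation}
\end{lem}

\begin{proof}
If $\eta$ has compact support, \eqref{eq:cont} with $\psi=\phi$ gives
\[
\Big|\frac d{dt}\|\eta\phi\|_2^2\Big|\le4\|\nabla\eta\|_\infty\|f\|_2\|\eta\phi\|_2 .
\]
For bounded $\eta$, multiply by a cutoff at a radius tending to infinity. For general $\eta$, use $\min\{\eta,R\}$ and monotone convergence.
\end{proof}

\begin{lem}[Coercivity at small charge]\label{lem:coer}
There is $\varepsilon_0>0$ with the following property. Let $(A,\phi)$ be a smooth configuration with $M,E<\infty$. Let $\eta\ge0$ be smooth, with $\eta$ and $\nabla\eta$ bounded. If $\int_{\operatorname{supp}\eta}|\phi|^2\le\varepsilon_0$, then
\[
\|D(\eta\phi)\|_2+\|\eta|\phi|^2\|_2\lesssim\|\eta f\|_2+\|\phi\nabla\eta\|_2 .
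\]
\end{lem}

\begin{proof}
By a cutoff we may assume that $\eta$ has compact support. By \eqref{eq:factor} and \eqref{eq:mu},
\[
\|D(\eta\phi)\|_2^2=\|D_+(\eta\phi)\|_2^2+\tfrac12\|\eta\mu\|_2^2\le\|D_+(\eta\phi)\|_2^2+\tfrac12\|\eta|\phi|^2\|_2^2 .
\]
The Sobolev inequality gives
\[
\|\eta|\phi|^2\|_2\lesssim\|\nabla(\eta|\phi|^2)\|_1\lesssim\sqrt{\varepsilon_0}\,\big(\|D(\eta\phi)\|_2+\|\phi\nabla\eta\|_2\big).
\]
Combine the two inequalities and take $\varepsilon_0$ small.
\end{proof}

\subsection{A circle of connections}
Write $\phi=\Phi_1-i\Phi_2$ with $\Phi_j\in\g$. Then $\Phi=\Re(\phi\,dz)=\Phi_jdx^j$ and $|\Phi|=|\phi|$. Put $\Phi^\theta=\Re(e^{i\theta}\phi\,dz)$.

\begin{lem}[Curvature identity]\label{lem:curv}
A smooth pair $(A,\phi)$ satisfies the Gauss law if and only if $F_{12}=-[\Phi_1,\Phi_2]$. In that case,
\begin{equation}\label{eq:curv}
F_{12}[A+\Phi^\theta]=-\Im(e^{i\theta}f),\qquad \dv\Phi+[A_j+\Phi_j,\Phi_j]=\Re f .
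\end{equation}
\end{lem}

\begin{proof}
We have $\mu=-2[\Phi_1,\Phi_2]$ and $f=D_j\Phi_j-i(D_1\Phi_2-D_2\Phi_1)$. Also
\[
F_{12}[A+\Phi]=F_{12}+[\Phi_1,\Phi_2]+D_1\Phi_2-D_2\Phi_1 .
\]
This proves the claims for $\theta=0$, since $[\Phi_j,\Phi_j]=0$. For general $\theta$, replace $\phi$ by $e^{i\theta}\phi$.
\end{proof}

\section{Vortices}\label{sec:vortices}

A map $u$ into $G$ has tension $u\dv(u^{-1}du)$. By Sacks--Uhlenbeck \cite{SU}, a harmonic map $\R^2\to G$ of finite Dirichlet energy extends smoothly to $S^2$. The first two lemmas are known \cite{Dun,Val,BR}. We include proofs to fix the normalization.

\begin{lem}[Zero energy configurations]\label{lem:zero}
Every vortex is a configuration with $E=0$. Every smooth configuration with $E=0$ and $0<M<\infty$ is gauge equivalent to a vortex.
\end{lem}

\begin{proof}
For a vortex, $B+\Phi=0$ and $B-\Phi=\omega^{-1}d\omega$ are flat. The sum of their curvatures gives the Gauss law, and the difference gives $\Im f=0$. Harmonicity gives $\Re f=\dv\Phi=0$.

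Conversely, if $f=0$, then $A\pm\Phi$ are flat. Choose a gauge with $A+\Phi=0$, and write $A-\Phi=-2\Phi=\omega^{-1}d\omega$. By \eqref{eq:curv}, $\omega$ is harmonic.
\end{proof}

\begin{lem}[Quantization]\label{lem:quant}
Every vortex has $M[Q]\in8\pi\mathbb N$.
\end{lem}

\begin{proof}
The connections $a=B+\Phi^\theta$ extend smoothly to $S^2$, and they are flat by \eqref{eq:curv}. So there is a unique smooth map $U:(\R/2\pi\mathbb Z)\times S^2\to G$ with $U^{-1}d_xU=a$ and $U(\theta,\infty)=1$. Let $\xi=U^{-1}\partial_\theta U$. Then
\[
\partial_\theta a_j=\partial_j\xi+[a_j,\xi],\qquad \partial_1a_2-\partial_2a_1=-[a_1,a_2].
\]
Integration by parts on $S^2$ gives
\[
\int_{S^2}\langle a_1,\partial_\theta a_2\rangle-\langle a_2,\partial_\theta a_1\rangle=\int_{S^2}\langle\xi,[a_1,a_2]\rangle .
\]
Now integrate in $\theta$. The terms containing $B$ drop out, and $\partial_\theta(\Phi_1^\theta,\Phi_2^\theta)=(\Phi_2^\theta,-\Phi_1^\theta)$. Hence the left side becomes $-2\pi M[Q]$. The right side becomes $\int U^*\sigma$, where $\sigma(Y_1,Y_2,Y_3)=\langle Y_1,[Y_2,Y_3]\rangle$ is the bi-invariant $3$-form.

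The group $H_3(G;\mathbb Z)$ is generated by the subgroup $SU(2)$ of a long root; see \cite[Section 4.4]{PS}. In our normalization this subgroup is a round sphere of radius $2$, and $\sigma$ restricts to its volume form. Thus the periods of $\sigma$ lie in $16\pi^2\mathbb Z$. Since $M[Q]>0$, the lemma follows.
\end{proof}

\begin{lem}[Slow decay at minimal charge]\label{lem:variance}
A vortex with $M[Q]=8\pi$ has $|x|Q\notin L^2$.
\end{lem}

\begin{proof}
Suppose that $|x|Q\in L^2$. Smoothness of $\omega$ at infinity gives $|Q|=|x|^{-2}(c+O(|x|^{-1}))$ for some $c\ge0$. So $c=0$ and $|Q|\lesssim|x|^{-3}$.

From $D_+Q=0$ and \eqref{eq:factor} we obtain
\[
\Delta|Q|^2=2|DQ|^2-|\mu|^2,\qquad |\nabla|Q|^2|^2\le2|DQ|^2|Q|^2 .
\]
With \eqref{eq:mu}, these give $\Delta\log(|Q|^2+\varepsilon)\ge-|Q|^2$ for all $\varepsilon>0$. Therefore
\[
w(x)=\log|Q(x)|^2+\frac1{2\pi}\int\log|x-y|\,|Q(y)|^2dy
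\]
is subharmonic. For large $|x|$ we have $w\le(-6+4)\log|x|+O(1)$. The maximum principle gives $w\equiv-\infty$, which is a contradiction.
\end{proof}

\section{Bubbling at bounded energy}\label{sec:bubbling}

We use three known results.

\begin{enumerate}
\item[(U)] \emph{Weak compactness} (Uhlenbeck \cite{U1}; \cite[Theorem A$'$]{Weh}). Let $a_n$ be smooth $G$-connections on $\R^2$ with curvatures bounded in $L^2$. Along a subsequence there are $g_n\in H^2_\loc(\R^2;G)$ such that $g_n\cdot a_n$ converges weakly in $H^1_\loc$. By density we may take $g_n$ smooth.

\item[(E)] \emph{Energy identity} (Li--Zhu \cite[Theorem 1.1 and Section 2]{LZ} with $p=\frac32$, extending Ding--Tian \cite{DT}). Let $u_n:\R^2\to G$ be smooth, with $\nabla u_n$ bounded in $L^2_\loc$ and tension bounded in $L^{3/2}_\loc$. Along a subsequence, $u_n\rightharpoonup u$ in $H^1_\loc$, and the convergence is strong away from a locally finite set $S$. For each $p\in S$ there are finitely many nonconstant harmonic maps $\omega^j:S^2\to G$, points $x_n^j\to p$ and scales $\lambda^j_n\to0$ such that $u_n(x_n^j+\lambda_n^j\,\cdot)\rightharpoonup\omega^j$ in $H^1_\loc$ and
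\begin{equation}\label{eq:orth}
\frac{\lambda^j_n}{\lambda^k_n}+\frac{\lambda^k_n}{\lambda^j_n}+\frac{|x_n^j-x_n^k|}{\lambda_n^j+\lambda_n^k}\to\infty\qquad(j\ne k).
\end{equation}
On a small disc $\mathbb D$ about $p$,
\begin{equation}\label{eq:EI}
\int_{\mathbb D}|\nabla u_n|^2\to\int_{\mathbb D}|\nabla u|^2+\sum_j\int_{\R^2}|\nabla\omega^j|^2 .
\end{equation}

\item[(R)] \emph{Regularity} (Sharp--Topping \cite[Theorem 1.1]{ST}). Let $u\in H^1(\mathbb D;\R^m)$ solve $-\Delta u=\Omega\cdot\nabla u+h$ weakly, with $\Omega\in L^2(\mathbb D;\mathfrak{so}(m)\otimes\R^2)$ and $h\in L^{3/2}$. Then $u\in W^{2,3/2}_\loc$.
\end{enumerate}

Given parameters $(x_n^j,\lambda_n^j)$, we write $Q^j_n(x)=(\lambda_n^j)^{-1}Q^j((x-x_n^j)/\lambda_n^j)$, and likewise for $1$-forms.

\begin{prop}[Fixed-time decomposition]\label{prop:bubbling}
Let $(A_n,\phi_n)$ be smooth configurations with bounded charge and energy. Assume that the measures $|\phi_n|^2dx$ are tight. Along a subsequence there exist:
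\begin{itemize}
\item smooth gauge transformations $g_n$;
\item a configuration $(A^*,\phi^*)\in H^1_\loc$ with $\phi^*,D^*\phi^*\in L^2$;
\item finitely many vortices $(B^j,Q^j)$, with $x_n^j\to x^j$ and $\lambda_n^j\to0$ satisfying \eqref{eq:orth},
\end{itemize}
such that
\begin{equation}\label{eq:decomp}
g_n\cdot\phi_n-\phi^*-\sum_jQ_n^j\to0\ \text{ in }L^2,\qquad g_n\cdot A_n-A^*-\sum_jB_n^j\to0\ \text{ in }L^2_\loc .
\end{equation}
Moreover, $\int|Q_n^j||Q_n^k|\to0$ for $j\ne k$, and
\begin{equation}\label{eq:measure}
|\phi_n|^2dx\rightharpoonup|\phi^*|^2dx+\sum_jM[Q^j]\,\delta_{x^j}.
\end{equation}
\end{prop}

\begin{proof}
We pass to subsequences freely.

\textbf{Step 1:} \emph{The two gauges.}
By \eqref{eq:curv} with $\theta=0,\pi$, the curvatures of $A_n\pm\Phi_n$ are bounded in $L^2$. By (U), there are smooth $g_n^\pm$ such that
\[
b_n^\pm:=g_n^\pm\cdot(A_n\pm\Phi_n)\rightharpoonup b^\pm\quad\text{in }H^1_\loc .
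\]
The convergence is strong in $L^q_\loc$ for every $q<\infty$. Take $g_n=g_n^+$, and rename $g_n\cdot(A_n,\phi_n)$ as $(A_n,\phi_n)$. Put $u_n=g_n^-(g_n^+)^{-1}$ and $J_n=u_n^{-1}du_n$. Then $A_n+\Phi_n=b_n^+$ and $u_n\cdot(A_n-\Phi_n)=b_n^-$. In other words,
\begin{equation}\label{eq:key}
A_n=b_n^+-\Phi_n,\qquad 2\Phi_n=-J_n+b_n^+-u_n^{-1}b_n^-u_n .
\end{equation}

\textbf{Step 2:} \emph{The map $u_n$ is almost harmonic.}
By \eqref{eq:key}, $J_n$ is bounded in $L^2_\loc$. The second identity in \eqref{eq:curv} reads
\[
\dv\Phi_n=\Re f_n-[b^+_{n,j},\Phi_{n,j}].
\]
Taking the divergence in \eqref{eq:key}, we find
\[
|\dv J_n|\lesssim|f_n|+|\nabla b_n^+|+|\nabla b_n^-|+|b_n^+||\phi_n|+|b_n^-||J_n| .
\]
Since $b_n^\pm$ is bounded in $L^6_\loc$, the right side is bounded in $L^{3/2}_\loc$. Thus (E) applies to $u_n$.

\textbf{Step 3:} \emph{Strong convergence.}
Fix $p\in S$ and a disc $\mathbb D$ as in (E). Let $J=u^{-1}du$ and $J^j=(\omega^j)^{-1}d\omega^j$. The weak convergences in (E) give
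\[
(J_n,J)_{L^2(\mathbb D)}\to\|J\|^2_{L^2(\mathbb D)},\qquad (J_n,J_n^j)_{L^2(\mathbb D)}\to\|J^j\|_2^2 .
\]
We also have $\int_{\mathbb D}|J||J_n^j|\to0$, and $\int|J_n^j||J_n^k|\to0$ for $j\neq k$. To see this, approximate in $L^2$ by bounded functions of compact support, and use $\lambda^j_n\to0$ and \eqref{eq:orth}. Expanding the square and using \eqref{eq:EI}, we conclude that
\[
J_n-J-\sum_jJ_n^j\to0\quad\text{in }L^2(\mathbb D).
\]
Away from $S$, we have $J_n\to J$ in $L^2_\loc$.

The other two terms in the formula for $2\Phi_n$ converge strongly in $L^2_\loc$. Define
\begin{equation}\label{eq:limit}
2\Phi^*=-J+b^+-u^{-1}b^-u,\qquad A^*=b^+-\Phi^*,
\end{equation}
and let $(B^j,Q^j)$ be the vortex \eqref{eq:vortex} associated with $\omega^j$. Then \eqref{eq:decomp} holds on every bounded set, with the vortices that concentrate near that set. The charges of these vortices add up to at most $\sup_nM[\phi_n]$. By Lemma~\ref{lem:quant}, there are finitely many in total. Discarding the points without a vortex, we may take $S$ finite. Tightness upgrades the first limit in \eqref{eq:decomp} to $L^2(\R^2)$. The decoupling and \eqref{eq:measure} follow.

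\textbf{Step 4:} \emph{Regularity of the radiation.}
By Step 2, $\dv J\in L^{3/2}_\loc$. As a matrix-valued function, $u$ satisfies
\[
\Delta u=(\partial_ju)J_j+u\dv J .
\]
Right multiplication by the skew-Hermitian matrix $J_j$ is antisymmetric for the inner product $\Re\operatorname{tr}(Y_1Y_2^\dagger)$. So (R) gives $u\in W^{2,3/2}_\loc$. By \eqref{eq:limit}, $A^*$ and $\phi^*$ lie in $L^6_\loc$.

Let $f^*\in L^2$ be a weak limit of $f_n$. Off $S$, the pair $(A_n,\phi_n)$ converges in $L^2_\loc$. Hence the Gauss law and the equation
\[
\partial_+\phi^*+[A_1^*+iA_2^*,\phi^*]=f^*
\]
hold in distributions on $\R^2\setminus S$. In both equations, the differentiated functions and the remaining terms are in $L^2_\loc$. Points have zero $H^1$-capacity, so the equations hold on $\R^2$. Therefore $\partial_+\phi^*\in L^2_\loc$. This gives $\phi^*\in H^1_\loc$, and then $A^*\in H^1_\loc$ by \eqref{eq:limit}.

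Finally, tightness and Lemma~\ref{lem:coer} bound the covariant gradient of $\phi_n$ in $L^2$ outside a large disc. Thus $D^*\phi^*\in L^2$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Limits at the final time}
Let $(A,\phi)$ be a finite energy solution on $[0,T)$, $T<\infty$. Solving an ordinary differential equation in $t$ at each $x$, we pass to the gauge $\widetilde A_t=0$. Then \eqref{eq:sd} gives
\begin{equation}\label{eq:temporal}
\partial_t\phi=iD_-f,\qquad|\partial_tA|\lesssim|\phi||f| .
\end{equation}

Apply Lemma~\ref{lem:flux} to cutoffs to the exterior of large discs. This shows that the measures $|\phi(t)|^2dx$, $t<T$, are tight. The same lemma shows that $\|\eta\phi(t)\|_2$ converges as $t\to T$ for every bounded Lipschitz $\eta\ge0$. Hence $|\phi(t)|^2dx$ converges weakly to a measure $\nu$ of total mass $M$, and
\begin{equation}\label{eq:fluxT}
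\|\eta\phi(t)\|_2\le\|\eta\|_{L^2(\nu)}+\sqrt{8E}\,\|\nabla\eta\|_\infty(T-t).
\end{equation}

\begin{prop}[Convergence in the temporal gauge]\label{prop:limit}
As $t\to T$, the pair $(A(t),\phi(t))$ converges in $L^1_\loc(\R^2)$ to some $(A^T,\phi^T)$.
\end{prop}

\begin{proof}
By \eqref{eq:temporal}, $\|\partial_tA\|_1\lesssim\sqrt{ME}$, so $A(t)$ converges. Since $\phi(t)$ is bounded in $L^2$, it suffices to prove that it converges in $L^1$ near each point $x_0$ with $\nu(\{x_0\})<\varepsilon_0$. This excludes only finitely many points.

Choose $r>0$ with $\nu(\overline{\mathbb D_{4r}(x_0)})<\varepsilon_0$. For $t$ near $T$, Lemma~\ref{lem:coer} applies on this disc. Together with the Gauss law and \eqref{eq:temporal}, it gives
\begin{equation}\label{eq:local}
\|D\phi\|_{L^2}+\|\phi\|_{L^4}+\|F_{12}\|_{L^2}+\|\partial_tA\|_{L^{4/3}}\lesssim1\quad\text{on }\mathbb D_{2r}(x_0).
\end{equation}
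In this proof, constants may depend on $r$, $M$ and $E$.

Let $P(t;x,y)$ be the parallel transport on $\g_{\mathbb C}$ from $y$ to $x$ along the segment, for the connection $A(t)$. Take $k\in C_c^\infty(\mathbb D_1(0))$ with $\int k=1$, and put $k_\varepsilon=\varepsilon^{-2}k(\cdot/\varepsilon)$. For $\varepsilon<r$ and $x\in\mathbb D_r(x_0)$, set
\[
\phi_\varepsilon(t,x)=\int k_\varepsilon(x-y)P(t;x,y)\phi(t,y)\,dy .
\]
Write $I[h]=|y-x|\int_0^1|h(x+s(y-x))|\,ds$. The transport equation along the segment gives
\[
|P\phi(y)-\phi(x)|\le I[D\phi],\qquad|\partial_tP|\lesssim I[\partial_tA].
\]
For fixed $x$, the map $y\mapsto P(t;x,y)$ is the passage to the radial gauge centered at $x$. In that gauge the connection is $O(I[F_{12}])$. Hence
\[
|PD_jf(y)-\partial_{y^j}(Pf(y))|\lesssim I[F_{12}]\,|f(y)| .
\]
Using \eqref{eq:temporal} and integrating by parts in $y$, we obtain
\[
|\partial_t\phi_\varepsilon(x)|\lesssim\int|\nabla k_\varepsilon||f(y)|+|k_\varepsilon|\big(I[F_{12}]\,|f(y)|+I[\partial_tA]\,|\phi(y)|\big)\,dy .
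\]
Substitute $y=x+\varepsilon w$, integrate first in $x\in\mathbb D_r(x_0)$, and use H\"older's inequality with \eqref{eq:local}. This gives
\[
\|\phi_\varepsilon-\phi\|_{L^1(\mathbb D_r(x_0))}\lesssim\varepsilon,\qquad\|\partial_t\phi_\varepsilon\|_{L^1(\mathbb D_r(x_0))}\lesssim\varepsilon^{-1}.
\]
Taking $\varepsilon=|t-t'|^{1/2}$, we conclude that $\|\phi(t)-\phi(t')\|_{L^1(\mathbb D_r(x_0))}\lesssim|t-t'|^{1/2}$.
\end{proof}

\subsection{Finite time}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]\

\textbf{Step 1:} \emph{The radiation is independent of the sequence.}
Let $t_n\to T$, and apply Proposition~\ref{prop:bubbling} to $(A(t_n),\phi(t_n))$. The concentrating vortices tend to zero in $L^1_\loc$. So $g_n\cdot(A(t_n),\phi(t_n))\to(A^*,\phi^*)$ in $L^1_\loc$. The identity
\[
dg_n=g_nA(t_n)-(g_n\cdot A(t_n))g_n
\]
shows that $g_n$ is bounded in $W^{1,1}_\loc$. Along a subsequence, $g_n\to g$ almost everywhere. By Proposition~\ref{prop:limit}, $dg=gA^T-A^*g$ and $\phi^*=g\phi^Tg^{-1}$. Thus $(A^*,\phi^*)=g\cdot(A^T,\phi^T)$ with $g\in W^{1,1}_\loc(\R^2;G)$.

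Fix one such limit $(A^*,\phi^*)$. If $(A',\phi')$ comes from another sequence, then $(A^*,\phi^*)=h\cdot(A',\phi')$ for some $h\in W^{1,1}_\loc(\R^2;G)$. We have $dh=hA'-A^*h$ with $A',A^*\in H^1_\loc$. Hence $h\in H^2_\loc$, and in particular $h$ is continuous.

Apply $h$ to the decomposition along the second sequence. By continuity, this replaces each vortex by its conjugate under the constant $h(x^j)$, up to $o(1)$ in $L^2$. That conjugate is again a vortex. We conclude that every sequence $t_n\to T$ has a subsequence along which \eqref{eq:decomp} holds with the \emph{same} $(A^*,\phi^*)$, and with $g_n\in H^2_\loc$.

\textbf{Step 2:} \emph{Quantization and resolution.}
By \eqref{eq:measure} and Lemma~\ref{lem:quant}, the measure $\nu$ has the form stated in (1). Here $Z$ is its set of atoms. Along any of the subsequences above, $\sum_{x^j=p}M[Q^j]=8\pi n_p$.

Let $d(t)$ be the infimum of
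\begin{multline*}
\Big\|g\cdot\phi(t)-\phi^*-\sum_jQ_j\Big\|_2+\sum_{m\ge1}2^{-m}\min\Big\{1,\Big\|g\cdot A(t)-A^*-\sum_jB_j\Big\|_{L^2(\mathbb D_m(0))}\Big\}\\
+\sum_{j\ne k}\int|Q_j||Q_k|+\sum_j\int\min\{|x-p_j|,1\}|Q_j|^2 .
\end{multline*}
The infimum is over $g\in H^2_\loc$, vortices $(B_j,Q_j)$, and points $p_j\in Z$ such that $\sum_{p_j=p}M[Q_j]=8\pi n_p$ for each $p$. By Step 1, every sequence $t_n\to T$ has a subsequence with $d(t_n)\to0$. Hence $d(t)\to0$. Choosing almost minimizers proves (2). It also shows that $Q_j(t)$ has charge $o(1)$ outside any fixed neighborhood of $p_j(t)$.

\textbf{Step 3:} \emph{Speed of collapse.}
Assume $Z\neq\emptyset$. Fix $R$, and take $r$ so small that the discs $\mathbb D_{2r}(p)$, $p\in Z$, are disjoint. Put
\[
\chi=\min\{1,(2-\dist(x,Z)/r)_+\},\qquad \eta=\chi\min\{\dist(x,Z)/(T-t),R\}.
\]
If $R(T-t)\le r$, then $\|\nabla\eta\|_\infty\le(T-t)^{-1}$. Since $\eta$ vanishes on $Z$, \eqref{eq:fluxT} gives
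\[
\|\eta\phi(t)\|_2\le R\|\chi\phi^*\|_2+\sqrt{8E}.
\]
By (2),
\[
\Big\|\eta\sum_jQ_j(t)\Big\|_2\le2R\|\chi\phi^*\|_2+\sqrt{8E}+o(1).
\]
By the decoupling and the last sentence of Step 2, the square of the left side equals the sum in \eqref{eq:speed}, up to $o(1)$. Let $t\to T$ and then $r\to0$. This proves (3).

\textbf{Step 4:} \emph{Dichotomy.}
Suppose that $Z=\emptyset$. Then $\R^2$ is covered by finitely many discs and one exterior region, whose slight enlargements have charge below $\varepsilon_0$ for $t$ near $T$. Lemma~\ref{lem:coer} then bounds $\|D\phi(t)\|_2$.

Suppose that $Z\ne\emptyset$. Then $E>0$, since otherwise \eqref{eq:flux} would give $\nu=|\phi(0)|^2dx$. Take $R^2=2E/\pi$ and $\Omega_t=\{\dist(x,Z)<R(T-t)\}$. By \eqref{eq:speed}, the vortices have total charge at most $4\pi+o(1)$ outside $\Omega_t$. So $\int_{\Omega_t}|\phi(t)|^2\ge3\pi$ for $t$ near $T$. Since $\#Z\le M/8\pi$, we have $|\Omega_t|\lesssim ME(T-t)^2$. The H\"older and Gagliardo--Nirenberg inequalities give
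\[
3\pi\le|\Omega_t|^{1/2}\|\phi(t)\|_4^2\lesssim M\sqrt E\,(T-t)\|D\phi(t)\|_2 .\qedhere
\]
\end{proof}

\subsection{Infinite time and the threshold}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
For $s=-1/t\in[-1,0)$ and $y=x/t$, define $\psi$ by
\[
\phi(t,x)=t^{-1}e^{i|x|^2/4t}\psi(s,y),
\]
and transport $A$ by the same change of variables. This is the inverse of \eqref{eq:pc}, so we obtain a smooth solution with the same charge. A direct computation gives
\[
D_+\psi(s,y)=-\tfrac i2\,t\,e^{-i|x|^2/4t}(z\phi+2itf)(t,x).
\]
By Proposition~\ref{prop:cauchy}(2), the energy of $\psi$ is constant and equals $\frac18\|x\phi^0\|_2^2$.

Apply Theorem~\ref{thm:finite} to $\psi$ at $s=0$. Call the singular set $V$ and the radiation $(A^*,\psi^*)$. Now return to the variables $(t,x)$. Rescaled vortices are vortices, and $|y-v|/|s|=|x-tv|$. We obtain \eqref{eq:speed2}, the decoupling, the statement about the connection, and
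\[
g(t)\cdot\phi(t)-e^{i|x|^2/4t}\Big(t^{-1}\psi^*(x/t)+\sum_jQ_j(t)\Big)\to0\quad\text{in }L^2 .
\]

Define $\phi^+$ by $\widehat{\phi^+}(y/2)=4\pi i\,\psi^*(y)$, where $\widehat h(\xi)=\int e^{-ix\cdot\xi}h\,dx$. The asymptotics of the free flow give $t^{-1}e^{i|x|^2/4t}\psi^*(x/t)=e^{it\Delta}\phi^++o_{L^2}(1)$. For the vortices, write
\[
\frac{|x|^2}{4t}=\frac{|x-tv_j|^2}{4t}+\frac{v_j\cdot x}2-\frac{|v_j|^2t}4 .
\]
By \eqref{eq:speed2}, $(e^{i|x-tv_j|^2/4t}-1)Q_j(t)\to0$ in $L^2$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
The first part follows the scheme of Merle's classification of minimal mass blow-up \cite{Mer}. Suppose that $T<\infty$. By Proposition~\ref{prop:cauchy}(3) and Theorem~\ref{thm:finite}, $Z\ne\emptyset$. So $M=8\pi$ and, after a translation, $\nu=8\pi\delta_0$. Using \eqref{eq:fluxT} with $\eta=\min\{|x|,R\}$ and letting $R\to\infty$, we get
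\[
\|x\phi(t)\|_2\le\sqrt{8E}\,(T-t).
\]
The $L^2$ norm of $z\phi+2i(t-T)f$ is conserved, and it tends to zero as $t\to T$. So this field vanishes. At $t=0$ this says that $q=e^{i|x|^2/4T}\phi^0$ satisfies $D_+q=0$. The configuration $(A^0,q)$ has zero energy, charge $8\pi$ and finite variance. This contradicts Lemmas~\ref{lem:zero} and~\ref{lem:variance}.

Now suppose that $|x|\phi^0\in L^2$ and $V\ne\emptyset$. Then $M=8\pi$, $V=\{v\}$ and $\psi^*=0$. The same use of \eqref{eq:fluxT}, for $\psi$, shows that $\|(x-tv)\phi(t)\|_2$ is bounded. View $v$ as a complex number. Then
\[
t(v\phi+2if)=(z\phi+2itf)-(z-tv)\phi
\]
is bounded in $L^2$. Since $\|v\phi+2if\|_2$ is conserved, it must be zero. Hence $q=e^{-iv\cdot x/2}\phi^0$ satisfies $D_+q=0$, and we reach the same contradiction.
\end{proof}

\appendix
\section{The Cauchy problem}\label{app}

The method here is standard. Parabolic gauges for abelian Chern--Simons--Schr\"odinger systems appear in \cite{Dem,LST}.

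\begin{prop}\label{prop:cauchy}
Let $(A^0,\phi^0)$ be regular data.
\begin{enumerate}
\item There is a maximal regular solution on some $[0,T)$, unique up to gauge.
\item The $L^2$ norm of $(\alpha z+\beta)\phi+(2i\alpha t+\gamma)D_+\phi$ is conserved if $\alpha=0$. It is conserved for all $\alpha$ if $|x|\phi^0\in L^2$.
\item If $T<\infty$, then $\sup_{t<T}\|D\phi(t)\|_2=\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
The symbol $*$ denotes a bilinear expression with constant coefficients, possibly involving conjugation.

\textbf{Step 1:} \emph{Existence.}
Write $A_j=A_j^0+a_j$, and put $A_t=\dv a$ and $W=F_{12}-\frac12\mu$. We solve the Schr\"odinger equation in \eqref{CSS} together with
\begin{equation}\label{eq:deturck}
F_{t1}=-\Re[\bar\phi,D_2\phi]-D_2W,\qquad F_{t2}=\Re[\bar\phi,D_1\phi]+D_1W .
\end{equation}
This system has the form
\[
\partial_ta-\Delta a=\mathcal N(a,\phi,\nabla a,\nabla\phi),\qquad\partial_t\phi-i\Delta\phi-2i[A_j,\partial_j\phi]=\mathcal N'(a,\phi,\nabla a).
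\]
Here $\mathcal N$ and $\mathcal N'$ are polynomials, affine in the gradients. Their coefficients are bounded with all derivatives, and their constant terms lie in $H^\infty$.

The matrices $i\ad A_j$ are Hermitian, so the first order term loses no derivative. In the $H^k$ estimate for $a$, move one derivative off $\mathcal N$. In the estimate for $\phi$, absorb the top derivative of $a$ by the dissipation. For $k\ge3$ this gives
\[
\frac d{dt}\|(a,\phi)\|_{H^k}^2+\|\nabla a\|_{H^k}^2\le C_k\big(\|(a,\phi)\|_{H^3}\big)\big(1+\|(a,\phi)\|^2_{H^k}\big).
\]
The same computation bounds differences in $L^2$. Friedrichs' regularization then yields an $H^\infty$ solution on a time interval independent of $k$.

The Schr\"odinger equation gives $D_t\mu=2D_j\Re[\bar\phi,D_j\phi]$. The Bianchi identity is $D_tF_{12}=D_1F_{t2}-D_2F_{t1}$. With \eqref{eq:deturck}, these yield $D_tW=D_jD_jW$. Since $W(0)=0$, we have $W\equiv0$, and \eqref{CSS} holds.

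\textbf{Step 2:} \emph{Uniqueness.}
Solving $\partial_tg=gA_t$, $g(0)=1$, puts a regular solution in the gauge $A_t=0$ and preserves regularity. We use this gauge from now on. Commuting derivatives gives
\begin{equation}\label{eq:higher}
(iD_t+D_jD_j)D^k\phi=\sum_{k_1+k_2+k_3=k}D^{k_1}\phi*D^{k_2}\phi*D^{k_3}\phi .
\end{equation}
We also have
\[
\partial_tA=\phi*D\phi,\qquad\partial_t\dv A=D\phi*D\phi+\phi*\phi*\phi*\phi+A*\phi*D\phi .
\]
For two regular solutions with the same data, the difference of the operators $D_jD_j$ involves only the differences of $A$ and $\dv A$. Hence these two equations, together with \eqref{eq:higher} for $k=0,1$, give a closed linear $L^2$ estimate for the difference of $(A,\dv A,\phi,D\phi)$. Gronwall's inequality gives uniqueness, and (1) follows.

\textbf{Step 3:} \emph{Conservation laws.}
Let $\psi$ be the field in (2). Integrate \eqref{eq:cont} against a cutoff at radius $R$. The resulting flux is
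\[
O\big(R^{-1}\|D_+\psi\|_{L^2(|x|\le2R)}\|\psi\|_{L^2(|x|\ge R)}\big).
\]
Since $D_+\psi=(\alpha z+\beta)f+(2i\alpha t+\gamma)D_+f$, this tends to zero boundedly on compact time intervals, provided $\psi$ is bounded in $L^2$ there. That is clear if $\alpha=0$, so $M$ and $E$ are conserved. Lemma~\ref{lem:flux} with $\eta=|x|$ then propagates finite variance, and the general case follows.

\textbf{Step 4:} \emph{Continuation.}
Suppose that $T<\infty$ and that $\|D\phi\|_2$ is bounded. The interpolation inequality
\[
\|D^j\phi\|_{2k/j}\lesssim\|\phi\|_\infty^{1-j/k}\|D^k\phi\|_2^{j/k}
\]
holds uniformly over metric connections, by the integration by parts in \cite[Section 12]{Ham}. So \eqref{eq:higher} gives
\[
\frac d{dt}\|D^k\phi\|_2^2\lesssim_k\|\phi\|_\infty^2\|D^k\phi\|_2^2 .
\]
The Brezis--Wainger inequality \cite{BW} states that
\[
\|v\|_\infty^2\lesssim(1+\|v\|_{H^1}^2)\log(e+\|v\|_{W^{1,4}}).
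\]
Applied to $v=|\phi|$, it gives $\|\phi\|_\infty^2\lesssim\log(e+\|D^2\phi\|_2)$. By Gronwall's inequality, $\|D^2\phi\|_2$ is bounded on $[0,T)$. Then every $D^k\phi$ is bounded in $L^2\cap L^\infty$.

Next, $\partial_x^m\partial_tA$ is a polynomial in covariant derivatives of $\phi$ and in derivatives of $A$ of order less than $m$. Each of its terms contains a factor $D^k\phi$. By induction on $m$, the fields $A-A^0$ and $\phi$, and their time derivatives, are bounded in every $H^m$. So the solution converges to regular data as $t\to T$. By Step 1 it extends beyond $T$, which contradicts maximality.
\end{proof}

\end{document}
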